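\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Hasse}{Hasse}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\pr}{pr}

\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\tG}{\widetilde{G}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\bS}{\overline{\mathcal{S}}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
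\newcommand{\cR}{\mathcal{R}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\bX}{\overline{\mathcal{X}}}
\newcommand{\bY}{\overline{\mathcal{Y}}}
\newcommand{\gO}{\mathfrak{O}}
\newcommand{\gP}{\mathfrak{P}}
\newcommand{\gd}{\mathfrak{d}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\tp}{{}^t}
\newcommand{\fin}{\mathrm{fin}}

\begin{document}

\title{Whittaker Coefficients on the Double Cover of $\GL_n$: Orthogonal Periods and Algebraicity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\tableofcontents

\section{Introduction}

\subsection{Overview}\label{sec:overview}

Let $G=\GL_n$ over $\Q$, where $n>1$, and let $\tG(\A)$ be the Kazhdan--Patterson double cover of $G(\A)$. Our automorphic forms are smooth and invariant under the group $A$ of positive real scalars, and all functions on $\tG$ are genuine. Let $N$ be the upper triangular unipotent group, let $\psi$ be the standard character of $\A/\Q$, and put $\theta(u)=\psi(\sum u_{i,i+1})$ for $u\in N(\A)$. The Whittaker function of an automorphic form $\Psi$ is
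$$W_\Psi(g)=\int_{N(\Q)\backslash N(\A)}\Psi(ug)\,\theta(u)\,du.$$

On $\tG$, Whittaker models are not unique, and the values of $W_\Psi$ are not given by a formula in the Hecke eigenvalues. When $n=2$ these values are the Fourier coefficients of forms of half-integral weight, about which there are two basic facts. Their products are sums of periods over classes of binary quadratic forms, by the formulas of Shintani \cite{Shi}, Kohnen \cite{Ko} and Katok--Sarnak \cite{KS}. For holomorphic forms, they are algebraic and have bounded denominators \cite{Shi,SS}. The purpose of this paper is to extend both facts to higher rank.

Let $\pi$ be a cuspidal automorphic representation of $G(\A)$. We write $\cA(\pi)$ for the space of smooth vectors in the sum of those cuspidal representations of $\tG(\A)$ whose Satake parameters (see \S\ref{sec:hecke}) agree with those of $\pi$ at almost all primes. In other words, $\cA(\pi)$ consists of the cusp forms with Shimura lift $\pi$.

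Let $S$ be a finite set of places containing $2$ and $\infty$, and let $K^S=\prod_{p\notin S}G(\Z_p)$. For a positive integer $d$ prime to $S$, let $t_d\in\tG(\A)$ be the standard lift of $\diag(1,\dots,1,d)$ at the primes outside $S$, and $1$ at the places in $S$. If $\Psi$ is fixed by $K^S$, put
$$c_\Psi(d)=d^{(n-1)/2}\,W_\Psi(t_d^{-1}).$$

Let $\cS$ be the variety of invertible symmetric matrices. Fix $\nu\in\cS(\Q_S)$ and a Haar measure on its orthogonal group $G_\nu\subset G(\Q_S)$. Let $\Z_S$ be the ring of $S$-integers and $\Gamma=G(\Z_S)$. A cusp form $\varphi$ on $G(\A)$ fixed by $K^S$ is a function on $\Gamma\backslash G(\Q_S)$. For coprime positive integers $d,d'$ prime to $S$, define
$$\Tr_\nu(\varphi;d,d')=\sum_x\ \prod_{p\mid d'}\Hasse_p(x)\int_{\Gamma_x\backslash g_xG_\nu}\varphi(g)\,dg.$$
Here $x$ runs over the finitely many $\Gamma$-classes of symmetric matrices over $\Z_S$ such that $\det x\in dd'\Z_S^\times$ and $\tp g_x\,x\,g_x=\nu$ for some $g_x\in G(\Q_S)$. The group $\Gamma_x$ is the stabilizer of $x$, and the Hasse invariant of $\diag(a_1,\dots,a_n)$ is $\prod_{i<j}(a_i,a_j)$. The integrals converge absolutely \cite{AGR}.

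\begin{theorem}\label{periodthm}
Let $\varphi$ be a vector in the contragredient $\overline\pi$ that is fixed by $K^S$, and let $\nu\in\cS(\Q_S)$. There are finitely many cusp forms $\Psi_j,\Psi'_j\in\cA(\pi)$, fixed by $K^S$, such that
$$\Tr_\nu(\varphi;d,d')=(dd')^{(n-1)/4}\sum_j c_{\Psi_j}(d)\,c_{\Psi'_j}(d')$$
for all coprime positive integers $d,d'$ prime to $S$.
\end{theorem}

There is no hypothesis on $n$ or on the local components of $\pi$. For a squarefree determinant the Hasse invariants separate the genera over $\Z_S$ that occur in the sum. So, by varying the factorization $dd'$, one obtains the period of $\varphi$ over each such genus.

To state the second result, let $\cD_k$ be the discrete series of $\GL_2(\R)$ of weight $k$ that is trivial on positive scalars. We say that $\pi$ has {\it orthogonal weight} if $n=2r$ and $\pi_\infty$ is induced from $\cD_{k_1}\otimes\cdots\otimes\cD_{k_r}$, where
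$$k_1>\cdots>k_r\ge2\ \text{ are even and }\ k_i-k_{i+1}\equiv2\pmod 4 .$$
For even $n$, this holds whenever $\pi$ contributes to cohomology with trivial coefficients. It also holds for cuspidal odd symmetric powers of newforms of even weight. By Clozel \cite{Cl}, such a $\pi$ is defined over a number field $\Q(\pi)$ and has a cuspidal conjugate $\pi^\alpha$, with the same component at infinity, for each $\alpha\in\Aut(\C)$. Let $\cC(\pi)$ be the space of functions
$$g\mapsto|\det g|^{1/4}\,W_\Psi(g),\qquad \Psi\in\cA(\pi),$$
on $\tG(\A_\fin)$. It records all the Whittaker coefficients of all the forms in $\cA(\pi)$.

\begin{theorem}\label{algthm}
Suppose $\pi$ has orthogonal weight.
\begin{enumerate}
\item The space $\cC(\pi)$ is spanned by functions whose values are algebraic numbers. They may be chosen with values in $\Q(\pi)\Q^{\rm ab}$.
\item Each $\alpha\in\Aut(\C/\Q^{\rm ab})$ carries $\cC(\pi)$ onto $\cC(\pi^\alpha)$.
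\item If $\Psi\in\cA(\pi)$ and $S$ is sufficiently large, then the numbers $d^{(k_1-1)/4}c_\Psi(d)$, with $d$ prime to $S$, generate a finitely generated subgroup of $\C$.
\end{enumerate}
\end{theorem}

For a form as in (1), the numbers in (3) therefore lie in one number field and have bounded denominators. When $n>2$ the symmetric space of $G$ is not Hermitian, and genuine representations of $\tG(\R)$ have no cohomology with finite-dimensional coefficients. So neither of the usual sources of a rational structure is available on the cover itself. The rational structure in Theorem \ref{algthm} comes from $G$, by way of orthogonal periods.

\subsection{The comparison of trace formulas and earlier work}\label{sec:comparison}

Both theorems come from an identity of distributions. For $\Phi\in C_c^\infty(\cS(\A))$ and $f\in C_c^\infty(\tG(\A))$, put
\begin{align*}
\Theta_\Phi(g)&=\int_A\ \sum_{x\in\cS(\Q)}\Phi(z^2\cdot\tp g\,x\,g)\,dz,\\
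\Pi_f(g)&=\int_A\int_{N(\Q)\backslash N(\A)}\ \sum_{\gamma\in G(\Q)}f(z^2\cdot\tp u\,\gamma\, g)\,\theta(u)\,du\,dz .
\end{align*}
Let $I_\pi(\Phi)$ be the value at $1$ of the Whittaker function of the projection of $\Theta_\Phi$ to $\pi$. Define $J_\pi(f)$ in the same way from the projection of $\Pi_f$ to $\cA(\pi)$. We write $\Delta_i$ for the upper left $i\times i$ minor and call the set where no $\Delta_i$ vanishes the {\it big cell}. Matching of local test functions is defined in \S\ref{sec:matching}.

\begin{theorem}\label{spectralthm}
Suppose $\Phi=\otimes\Phi_v$ and $f=\otimes f_v$ match at every place, and $\Phi_\infty$ and $f_\infty$ are supported in the big cell. Then $I_\pi(\Phi)=J_\pi(f)$.
\end{theorem}

Our starting point was Hakim's paper \cite{H}. It shows that a tame supercuspidal representation of $\GL_n(F)$, for $p$ odd, has a four-dimensional space of embeddings in $C^\infty(\cS(F))$ when its central character is even. Zou \cite{Z} removed the tameness assumption. Hakim points out that these embeddings ought to be correlated with Whittaker functionals on the double cover. Theorem \ref{periodthm} makes that correlation explicit for the embeddings given by period integrals.

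The comparison in Theorem \ref{spectralthm} was proposed by Jacquet \cite{J1} and developed by Mao \cite{M}. Do proved the fundamental lemma for the unit element in positive characteristic and in large residue characteristic, and he treated the singular orbits when the residue characteristic is large (see \cite{Do1,Do2}). Offen \cite{O} found the Fourier inversion formula for the integrals on $\cS$, which is essentially our Lemma \ref{symslice}. The expectation that an orthogonal period is a finite sum of products of metaplectic Whittaker coefficients is discussed by Chinta and Offen \cite{CO1,CO2}, who obtained a formula of this kind for an Eisenstein series on $\GL_3$. For other groups without Shimura varieties, see the work of Leslie and Pollack \cite{LP} on half-integral weight and that of Pollack \cite{P} on algebraicity in integral weight.

We work globally only over $\Q$. We do not prove multiplicity one for $\tG$, and we do not determine the least number of terms needed in Theorem \ref{periodthm}. Nor do we know whether the congruence condition on the weights in Theorem \ref{algthm} is necessary.

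\subsection{Outline of the proofs}

The local arguments follow Jacquet's method for Hermitian matrices \cite{J2,J3}, which rests on the Fourier transform. (See also \cite{AG,MaW}.) The obstacle is that $\tG$ is not an open set in a vector space. In \S\ref{sec:kloosterman} we replace the space of matrices by $\widetilde{\SL}_n(F)\times F$, and we replace the Fourier transform by the exchange of root subgroups that occurs in the functional equation for $\GL_n\times\GL_1$ in \cite{JPSS}. This operation acts on Kloosterman integrals exactly as the Fourier transform of symmetric matrices does.

In \S\ref{sec:spherical} we prove an uncertainty principle, in the spirit of \cite{J3}, whose hypotheses involve only the determinant. It identifies the function on $\tG$ that matches the integral quadratic forms of a given determinant, and it shows that matching respects Hecke operators. Section \ref{sec:real} contains what we need at the real place, and \S\ref{sec:global} contains the proof of Theorem \ref{spectralthm}.

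In \S\ref{sec:eval} we evaluate the identity. The explicit test functions give Theorem \ref{periodthm}. For Theorem \ref{algthm} we use the fact that the symmetric space of $\SO(r,r)$ has dimension $r^2$, which is the lowest degree of cuspidal cohomology for $\GL_{2r}$. Hence $I_\pi$ is computed by integrating a cohomology class over cycles. For $n=2$ this idea is Shintani's.

\section{The double cover}

\subsection{Generators and relations}

Let $F$ be $\R$ or a finite extension of $\Q_p$. In \S\S2--5 we write $G$, $N$, $\cS$ for sets of $F$-points, adding a subscript $n$ when necessary. Let $H$ be the central extension of $\SL_n(F)$ by $\{\pm1\}$ attached to the Hilbert symbol $(\cdot,\cdot)$, with $H=\{\pm1\}$ if $n=1$. Unipotent subgroups lift canonically to $H$, and $\bx_{ij}(a)$ denotes the lift of $1+aE_{ij}$. Conjugation by $G$ also lifts, and
$$\tG=H\rtimes\{\bt_n(a):a\in F^\times\},$$
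where $\bt_n(a)$ acts as $\diag(1,\dots,1,a)$. This is the untwisted cover of \cite{KP}. Put
\begin{gather*}
s_k=\bx_{k,k+1}(1)\,\bx_{k+1,k}(-1)\,\bx_{k,k+1}(1),\qquad v_k=s_ks_{k+1}\cdots s_{n-1},\qquad v_n=1,\\
\bt_k(a)=v_k\,\bt_n(a)\,v_k^{-1},\qquad \bt(a_1,\dots,a_n)=\bt_1(a_1)\cdots\bt_n(a_n).
\end{gather*}
On the standard basis, $v_k$ fixes $e_j$ for $j<k$, sends $e_j$ to $-e_{j+1}$ for $k\le j<n$, and sends $e_n$ to $e_k$. The element $\bt_{k+1}(1/a)\bt_k(a)s_k=\bt_{k+1}(a)^{-1}s_k\bt_{k+1}(a)$ is Steinberg's $w_{k,k+1}(a)$. So his relations \cite{St} give
\begin{gather}
\bt_i(a)\bt_i(b)=\bt_i(ab),\qquad \bt_i(a)\bt_j(b)=(a,b)\,\bt_j(b)\bt_i(a)\quad(i\ne j),\label{torusrel}\\
\bx_{k,k+1}(a)=\bx_{k+1,k}(1/a)\ \bt_{k+1}(1/a)\,\bt_k(a)\,s_k\ \bx_{k+1,k}(1/a).\label{sltwo}
\end{gather}
The $\bx_{ij}$ and $\bt_i$ with indices in an interval of length $m$ generate, with $\pm1$, a copy of $\tG_m$. Elements $g,g'$ of disjoint blocks commute up to $(\det g,\det g')$.

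Transposition lifts to the anti-automorphism $\iota$ of $\tG$ that exchanges $\bx_{ij}(a)$ with $\bx_{ji}(a)$ and fixes $\bt_n(a)$. Since $\iota(s_k)=s_k^{-1}$, it fixes each $\bt_k(a)$. Therefore
\begin{equation}\label{iotahasse}
\iota(\bt(a))=\Hasse(a)\,\bt(a).
\end{equation}
We put $g^*=\iota(g)^{-1}$. Globally, the splitting over $G(\Q)$ is generated by the $\bx_{ij}(\Q)$ and $\bt_n(\Q^\times)$. The map $z\mapsto\bt(z,\dots,z)$ embeds $A$ in the center of $\tG(\R)$.

\subsection{The Weil index}

Fix a nontrivial character $\psi$ of $F$, and use the self-dual measure on each coordinate. The Weil index $\gamma(x)$ of $x\in\cS_m$ is the eighth root of unity such that
\begin{equation}\label{weil}
\int\xi(v)\,\psi(\tp vxv)\,dv=\gamma(x)\,|\det 2x|^{-1/2}\int\widehat\xi(w)\,\psi(-\tp wx^{-1}w/4)\,dw
\end{equation}
for Schwartz functions $\xi$ on $F^m$. It is multiplicative in direct sums, and $\gamma(a)\gamma(b)=\gamma(1)\gamma(ab)(a,b)$. So it depends only on the discriminant and the Hasse invariant. It satisfies the product formula. When the residue characteristic is odd and $\psi$ is unramified, it is $1$ on units.

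\subsection{Hecke algebras}\label{sec:hecke}

Suppose $F$ is $p$-adic, with integers $\gO$, prime ideal $\gP=\varpi\gO$, valuation $v$ and residue field of odd order $q$. The $\bx_{ij}(\gO)$ and $\bt_n(\gO^\times)$ generate a copy of $K=\GL_n(\gO)$ in $\tG$. We write $1_{gKg'}$ for the genuine function that equals $1$ on $gKg'$ and vanishes outside $\pm gKg'$.

Let $\cR_n=\C[X_1^{\pm1},\dots,X_n^{\pm1}]^{S_n}$, identified with the spherical Hecke algebra of $G$. The Satake isomorphism for $\tG$ (see \cite{Mc}) attaches to $h\in\cR_n$ a bi-$K$-invariant function $\tilde h$ on $\tG$. It acts by $h(X_1,\dots,X_n)$ on the spherical vector of a principal series induced from a representation of the torus in which $\bt_i(\varpi^2)$ acts by $X_i$. We call $\{X_1,\dots,X_n\}$ the Satake parameter of this vector. The groups and their Hecke algebras act on test functions by
$$(g\Phi)(x)=\Phi(\tp g\,x\,g),\qquad(\rho(g)f)(y)=f(yg).$$

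\section{Kloosterman integrals}\label{sec:kloosterman}

\subsection{Matching}\label{sec:matching}

For $a=\diag(a_1,\dots,a_n)$, put $\varepsilon(a)=\prod_{i<n}(\gamma(a_i)|a_i|)^{n-i}$. For $\Phi\in C_c^\infty(\cS)$ and $f\in C_c^\infty(\tG)$, define
\begin{align*}
\omega_\Phi(a)&=\prod_{i<n}|a_i|^{(n-i)/2}\int_N\Phi(\tp u\,a\,u)\,\theta(u)^2\,du,\\
\omega_f(a)&=\varepsilon(a)\,|\det a|^{-(n-1)/4}\int_{N\times N}f(\tp u_1\,\bt(a)\,u_2)\,\theta(u_1u_2)\,du_1\,du_2.
\end{align*}

\begin{definition}
The functions $\Phi$ and $f$ \textbf{match} if $\omega_\Phi=\omega_f$.
\end{definition}

On either side, the functions supported in the big cell give exactly the smooth compactly supported functions on the diagonal torus. So they always have matching partners of the same kind. For $F=\R$, translating $\Phi$ and $f$ by the same positive scalar preserves matching.

For the rest of this section $F$ is $p$-adic, and $p=2$ is allowed. Let $\bS$ be the space of all symmetric matrices. The formula for $\omega_\Phi$ makes sense for $\Phi\in C_c^\infty(\bS)$ and $a\in(F^\times)^{n-1}\times F$. To enlarge $\tG$ in a parallel way, put
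$$\theta_c(u)=\psi(u_{12}+\cdots+u_{n-2,n-1}+c\,u_{n-1,n}),\qquad c\in F.$$
For genuine $\phi\in C_c^\infty(H\times F)$, define
$$\omega_\phi(a)=\varepsilon(a)\int_{N\times N}\phi(\tp u_1\,t\,u_2,\,c)\,\theta(u_1)\,\theta_c(u_2)\,du_1\,du_2,$$
where $t=\bt(a_1,\dots,a_{n-1},(a_1\cdots a_{n-1})^{-1})$ and $c=\det a$. Conjugating $u_2$ by $\bt_n(c)$ shows that
\begin{equation}\label{fphi}
\omega_f=\omega_\phi\qquad\text{if}\qquad\phi(g,c)=|c|^{3(n-1)/4}f(g\,\bt_n(c)).
\end{equation}

Let $\cX_n\subset\bX_n$ be the spaces of functions $\omega_\Phi$ coming from $\cS$ and $\bS$. Let $\cY_n\subset\bY_n$ be the spaces of functions $\omega_f$ and $\omega_\phi$. In each case, the smaller space consists of the elements of the larger one on whose support $\det a$ stays in a compact subset of $F^\times$. Note that $\cX_n$ is stable under multiplication by locally constant functions of the determinant and the Hasse invariant.

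If $n\ge2$, we also obtain $\bY_n$ by using $\phi\in C_c^\infty(H)$, independent of $c$. Indeed, right convolution of such a $\phi$ along $\bx_{n-1,n}(F)$ multiplies $\omega_\phi$ by an arbitrary element of $C_c^\infty(F)$ evaluated at $c$, and $\phi$ is fixed by some such convolution.

\subsection{Slices}

We write $a=(a',a_n)$.

\begin{definition}
Let $\cK_1=C_c^\infty(F)$. For $n\ge2$, let $\cK_n$ be the space of functions $\omega$ on $(F^\times)^{n-1}\times F$ such that:
\begin{itemize}
\item $\omega(a',\cdot)\in C_c^\infty(F)$ for each $a'$,
\item $v(\det a')$ is bounded below on the support of $\omega$,
\item for each $b\in F^\times$ the \textbf{slice}
$$\omega[b](a')=\gamma(ba')^{-1}\,\psi(b/a_{n-1})\int_F\omega(a',s)\,\psi(-s/b)\,ds$$
extends to an element of $\cK_{n-1}$.
\end{itemize}
\end{definition}

For $\omega\in\cK_n$ and $a\in(F^\times)^n$, put
\begin{align*}
\omega^{(k)}(a)&=\omega[a_n]\cdots[a_{k+1}](a_1,\dots,a_k),\\
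\check\omega(a)&=\int_F\omega^{(1)}(s,a_2,\dots,a_n)\,\psi(-s/a_1)\,ds.
\end{align*}
By Fourier inversion, each of these functions determines $\omega$. For $\Phi\in C_c^\infty(\bS)$, let $\widehat\Phi(y)=\int\Phi(x)\psi(-\tr xy)\,dx$. For $z\in F^{n-1}$, let $u(z)=\prod_i\bx_{in}(z_i)$.

\begin{lemma}\label{symslice}
If $\Phi\in C_c^\infty(\bS)$ then $\omega_\Phi\in\cK_n$ and
$$\check\omega_\Phi(a)=|2|^{n(n-1)/4}\prod_j|a_j|^{-(j-1)/2}\int_N\widehat\Phi(u\,a^{-1}\,\tp u)\,\theta(u)^{-2}\,du.$$
\end{lemma}

\begin{proof}
The first two conditions hold because $(u,a_n)\mapsto\tp uau$ is a closed embedding and $\Delta_{n-1}$ is bounded on the support of $\Phi$.

Write a symmetric matrix as $(x',v,c)$, where $x'$ is its upper left block and $(v,c)$ is its last column. Put $y=1/b$ and
$$\Phi_1(x',v)=\int\Phi(x',v,c)\psi(-cy)\,dc,\qquad\Phi_2(x',w)=\int\Phi_1(x',v)\psi(-2\,\tp vw)\,dv.$$
Let $x'=\tp u'a'u'$ with $u'\in N_{n-1}$, and let $e=e_{n-1}$. We have
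$$\tp u(z)\diag(x',s)\,u(z)=(x',\ x'z,\ s+\tp zx'z).$$
So the integral over $z$ and $s$ in the definition of $\omega_\Phi[b]$ is
\begin{multline*}
\int\Phi_1(x',x'z)\,\psi(y\,\tp zx'z+2z_{n-1})\,dz\\
=|\det x'|^{-1}\,\psi(-b/a_{n-1})\int\Phi_1(x',v-be)\,\psi(y\,\tp v\,x'^{-1}v)\,dv.
\end{multline*}
Here we used $\tp e\,x'^{-1}e=1/a_{n-1}$. Apply (\ref{weil}) and substitute $w=2yz$. The result is $|\det x'|^{-1/2}\psi(-b/a_{n-1})\,\gamma(bx')\,\Phi_b(x')$, where
$$\Phi_b(x')=|2y|^{(n-1)/2}\int\Phi_2(x',yz)\,\psi(-y\,\tp zx'z-2z_{n-1})\,dz.$$
This function lies in $C_c^\infty(\bS_{n-1})$, and we have shown that $\omega_\Phi[b]=\omega_{\Phi_b}$. Moreover,
$$\widehat{\Phi_b}(y')=|2y|^{(n-1)/2}\int\widehat\Phi\bigl(u(z)\diag(y',y)\,\tp u(z)\bigr)\,\psi(-2z_{n-1})\,dz.$$
The lemma follows by induction on $n$.
\end{proof}

\subsection{Exchanging root subgroups}

Let $n\ge2$. For $1\le k\le n-1$, let $U_k\subset H$ be generated by the root subgroups
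$$\bx_{ij}\ \ (i<j<n),\qquad\bx_{in}\ \ (i<k),\qquad\bx_{nj}\ \ (k<j<n).$$
Then $v_kU_kv_k^{-1}=\{u\in N:u_{k,k+1}=0\}$, and $U_{n-1}$ is itself the subgroup $u_{n-1,n}=0$ of $N$. The formula for $\theta_0$ defines a character of each $U_k$. Let $\cW_k$ be the space of smooth genuine functions on $H$, compactly supported modulo $U_k$, with $W(gu)=\theta_0(u)^{-1}W(g)$ for $u\in U_k$.

For $k\le n-2$, the groups $\bx_{kn}(F)$ and $\bx_{n,k+1}(F)$ normalize $U_k\cap U_{k+1}$ and fix its character $\theta_0$. Also
$$\bx_{kn}(x)\,\bx_{n,k+1}(y)=\bx_{n,k+1}(y)\,\bx_{kn}(x)\,\bx_{k,k+1}(xy).$$
Hence integration along $\bx_{n,k+1}(F)$ is a map $W_{k+1}\mapsto W_k$ from $\cW_{k+1}$ to $\cW_k$ that satisfies
\begin{equation}\label{exchange}
W_k(g\,\bx_{kn}(x))=\int W_{k+1}(g\,\bx_{n,k+1}(y))\,\psi(-xy)\,dy.
\end{equation}
By Fourier inversion it is bijective, and its inverse is integration along $\bx_{kn}(F)$.

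Given $\phi\in C_c^\infty(H)$, put $W_{n-1}(g)=\int_{U_{n-1}}\phi(gu)\theta_0(u)\,du$, and define $W_{n-2},\dots,W_1$ by these maps. For diagonal $t\in H$ and $y\in F^\times$, put
\begin{align*}
\Omega_n(t\,\bt_n(y))&=\int_{N\times N}\phi(\tp u_1\,t\,u_2)\,\theta(u_1)\,\theta_y(u_2)\,du_1\,du_2,\\
\Omega_k(t\,\bt_k(y))&=\int_NW_k(\tp u\,t\,v_k\,\bx_{nk}(y))\,\theta(u)\,du\qquad(k<n).
\end{align*}
These are genuine functions on the diagonal torus of $\tG$. Finally, let
$$\varepsilon_k(a)=\varepsilon(a)\prod_{j>k}\Bigl(|a_j/\det a|\prod_{i<j}\gamma(a_ia_j)^{-1}\Bigr).$$

\begin{lemma}\label{metaslice}
We have $\omega_\phi\in\cK_n$, and $\omega_\phi^{(k)}(a)=\varepsilon_k(a)\,\Omega_k(\bt(a))$ for $1\le k\le n$.
\end{lemma}

\begin{proof}
The map $(u_1,u_2)\mapsto\tp u_1tu_2v_k$ is a closed embedding of $N\times N$. So $\Omega_k(t\,\bt_k(y))$ extends to an element of $C_c^\infty(F)$ in the variable $y$. The minor $\Delta_{k-1}$ is right $U_k$-invariant, hence bounded on the support of $W_k$. So $|t_1\cdots t_{k-1}|$ is bounded on the support of $\Omega_k$.

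For $k\le n-1$ and $x\in F^\times$, we compute $\int_NW_k(\tp u\,t\,v_{k+1}\bx_{kn}(x))\theta(u)\,du$ in two ways. By (\ref{exchange}), or by Fourier inversion if $k=n-1$, it equals $\int\Omega_{k+1}(t\,\bt_{k+1}(y))\psi(-xy)\,dy$. On the other hand, put $\tau=t\,\bt_{k+1}(1/x)$. Then (\ref{sltwo}) gives
$$t\,v_{k+1}\,\bx_{kn}(x)=t\,\bx_{k,k+1}(x)\,v_{k+1}=\bx_{k+1,k}(\tau_{k+1}/\tau_k)\ \tau\,\bt_k(x)\ v_k\,\bx_{nk}(1/x).$$
So the integral also equals $\psi(-\tau_{k+1}/\tau_k)\,\Omega_k(\tau)$. Substituting $s=xy$, we obtain
\begin{equation}\label{recursion}
\Omega_k(\tau)=\psi(\tau_{k+1}/\tau_k)\,|\det\tau|\int\Omega_{k+1}(\tau\,\bt_{k+1}(s))\,\psi(-s)\,ds.
\end{equation}

The factor $\varepsilon_k(a)$ depends on $a_k$ only through $\prod_{j>k}\gamma(a_k)\gamma(a_ka_j)^{-1}$. Replacing $a_k$ by $sa_k$ therefore multiplies it by $(s,a_{k+1}\cdots a_n)$. By (\ref{torusrel}), this replacement turns $\varepsilon_k(a)\Omega_k(\bt(a))$ into $\varepsilon_k(a)\Omega_k(\bt(a)\bt_k(s))$. Now (\ref{recursion}) says exactly that $\varepsilon_k\Omega_k$ is obtained from $\varepsilon_{k+1}\Omega_{k+1}$ by taking the slice at $a_{k+1}$. Since $\varepsilon_n\Omega_n=\omega_\phi$, the lemma follows.
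\end{proof}

\subsection{Existence of matching functions}

We call $x\in\bS$ {\it relevant} if $\theta^2$ is trivial on its stabilizer in $N$. Every $N$-orbit contains a matrix with at most one nonzero entry in each column. For such an $x$, let $\xi_i$ be the nonzero entry of column $i$, if there is one, and let $w(i)$ be its row. A strictly upper triangular $Z$ lies in the Lie algebra of the stabilizer exactly when $xZ$ is skew. This applies to $E_{i,i+1}$ if column $i$ is zero, and to $\xi_i^{-1}E_{i,i+1}-\xi_{i+1}^{-1}E_{w(i+1),w(i)}$ if $w(i+1)<w(i)$. So, if $x$ is relevant, only its last column can vanish, and
\begin{equation}\label{relevant}
w(i+1)<w(i)\quad\Longrightarrow\quad w(i+1)=w(i)-1\ \text{ and }\ \xi_{i+1}=\xi_i.
\end{equation}
The same holds over $\R$. We also note that a permutation with $w(i+1)\ge w(i)-1$ for all $i$ reverses the interval $\{1,\dots,w(1)\}$.

Call $\Phi$ {\it negligible} if it is a sum of functions $u\Phi'-\theta(u)^{-2}\Phi'$ with $u\in N$.

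\begin{proposition}\label{transfer}
We have $\bX_n=\bY_n$ and $\cX_n=\cY_n$. If $\Phi\in C_c^\infty(\bS)$ and $\omega_\Phi=0$, then $\Phi$ is negligible.
\end{proposition}

\begin{proof}
The second equality follows from the first. The case $n=1$ is trivial, and we argue by induction.

{\it Step 1: functions supported where $\Delta_i\ne0$, for some $i<n$.} Let $U$ be the unipotent radical of the standard parabolic subgroup of type $(i,n-i)$. In this step we write $a=(a',a'')$ with $a'$ of size $i$. The open set $\Delta_i\ne0$ in $\bS$ is $\cS_i\times\bS_{n-i}\times U$. Integrating first over $U$, we see that the functions $\omega_\Phi$ coming from this set fill out $\cX_i\otimes\bX_{n-i}$. By induction, such a $\Phi$ is negligible if $\omega_\Phi=0$.

The corresponding open set in $H\times F$ consists of the points
$$\bigl(\tp u_1\,g'\,h\,\bt_n(\det g')^{-1}u_2,\ c''\det g'\bigr),$$
with $u_1,u_2\in U$, $g'\in\tG_i$, $h\in H_{n-i}$ and $c''\in F$. Integration over $U\times U$ against $\theta\otimes\theta_c$ yields an arbitrary test function of $(g',h,c'')$ that is genuine in $g'$ and in $h$. Moving an element of $N_{n-i}$ past $\bt_n(\det g')^{-1}$ changes $\theta_c$ into $\theta_{c''}$, with a power of $|\det g'|$ as Jacobian. Also
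$$\varepsilon(a)=\varepsilon(a')\,\varepsilon(a'')\,\bigl(\gamma(a')|\det a'|\bigr)^{n-i}.$$
The extra factors preserve $\cY_i=\cX_i$. So the functions $\omega_\phi$ fill out $\cY_i\otimes\bY_{n-i}$, which is the same space as before.

{\it Step 2: the dual open set.} Let $\Delta^*(y)$ be the lower right minor of $y$ of size $n-1$, and now write $a=(a_1,a'')$. Let $U$ be the unipotent radical of type $(1,n-1)$. The set $\Delta^*\ne0$ consists of the matrices $u\diag(y_1,x^{-1})\,\tp u$ with $u\in U$, $y_1\in F$ and $x\in\cS_{n-1}$. Let $\widehat\Phi$ run over the functions supported there. By Lemma \ref{symslice}, $\omega_\Phi^{(1)}$ fills out $C_c^\infty(F)\otimes\cX_{n-1}$. Again, such a $\Phi$ is negligible if $\omega_\Phi=0$.

On the other side, let $W_1$ run over the elements of $\cW_1$ supported where the matrix entry $g_{1n}$ is nonzero. Modulo right translation by the groups $\bx_{nj}(F)$ with $1<j<n$, this set is parametrized by
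$$\tp u\ g''\,\bt_1(\det g'')^{-1}\,v_1\,\bx_{n1}(y),\qquad u\in U,\quad g''\in\tG_{n-1},\quad y\in F,$$
where $g''$ lies in the lower block. The rest of $U_1$ acts by right translation of $g''$ by $N_{n-1}$, with character $\theta$. So $\Omega_1(\bt(a'')\bt_1(a_1))$ is the Kloosterman integral at $a''$ of an arbitrary test function of $(g'',y)$, taken at $y=\det a$.

Now $\bt(a)=(a_1,\det a'')\,\bt(a'')\bt_1(a_1)$, and $(a_1,\det a'')\,\varepsilon_1(a)$ does not depend on $a_1$. Setting $a_1=1$ shows that the latter is $\varepsilon(a'')$ times a nowhere zero function of the determinant and the Hasse invariant of $a''$. By Lemma \ref{metaslice} and induction, $\omega_\phi^{(1)}$ also fills out $C_c^\infty(F)\otimes\cX_{n-1}$.

{\it Step 3: the functions in Steps 1 and 2 span $\bX_n$.} Let $\mathcal Z\subset\bS$ be the set where $\Delta_1=\cdots=\Delta_{n-1}=0$. By (\ref{relevant}), its relevant orbits are those of the matrices $zJ$, where $z\in F^\times$ and $J$ is the antidiagonal permutation matrix. The orbit of $zJ$ is the affine space of matrices $zJ+l$ with $l_{ij}=0$ for $i+j\le n+1$. Its orbital integral is
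$$D_z(\Phi)=\int\Phi(zJ+l)\ \psi\Bigl(z^{-1}\!\!\sum_{i+j=n+2}l_{ij}\Bigr)\,dl,$$
which vanishes for $z$ outside a compact subset of $F^\times$. The union of these orbits is closed in $\mathcal Z\cap\cS$. The other orbits contribute nothing to the coinvariants, by \cite[Theorem 6.9]{BZ}. So if all $D_z(\Phi)$ vanish, then $\Phi$ differs by a negligible function from a function that vanishes on $\mathcal Z$. The latter is a sum of functions as in Step 1, by a partition of unity in the variables $\Delta_1,\dots,\Delta_{n-1}$.

The Fourier transform of $D_z$ is supported on the matrices $y$ with $y_{ij}=-1/z$ for $i+j=n+2$ and $y_{ij}=0$ for $i+j>n+2$. There $\Delta^*(y)=\pm z^{1-n}$, with a sign that depends only on $n$. For $\xi\in C_c^\infty(F^\times)$, define $\Phi^\xi$ by multiplying $\widehat\Phi$ by $\xi\circ\Delta^*$. Then $\Phi^\xi$ is as in Step 2, and
\begin{equation}\label{singular}
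D_z(\Phi^\xi)=\xi(\pm z^{1-n})\,D_z(\Phi).
\end{equation}
For suitable $\xi$, all $D_z(\Phi-\Phi^\xi)$ vanish. This proves the claim.

{\it Step 4: the functions in Steps 1 and 2 span $\bY_n$.} Given $W=W_{n-1}$ and $\xi$, let $W^\xi\in\cW_{n-1}$ correspond to $\xi(g_{1n})W_1(g)$. One passes from $\cW_1$ to $\cW_{n-1}$ by integrating along the groups $\bx_{kn}(F)$. These do not change $g_{1n}$ on the closed set $g_{11}=\cdots=g_{1,n-1}=0$, so $W^\xi=\xi(g_{1n})W$ on that set. On it, $g_{1n}$ is nonzero and $U_{n-1}$-invariant. So, for suitable $\xi$, the function $W-W^\xi$ vanishes on it, and in particular on the closed Bruhat cell.

Consider the cell of a monomial matrix whose nonzero entry in row $j$ lies in column $w(j)$. If $w(j+1)<w(j)-1$ for some $j$, then left translation of this matrix by $\bx_{j+1,j}(F)$ is right translation by a subgroup of $[N,N]$. In that case no orbit of $\tp N\times U_{n-1}$ in the cell is relevant. Otherwise $\Delta_{w(1)}\ne0$ on the cell, and $w(1)<n$ unless the cell is the closed one. By \cite[Theorem 6.9]{BZ}, $W-W^\xi$ has the same Kloosterman integrals as a sum of functions as in Step 1. This proves that $\bX_n=\bY_n$.

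{\it Step 5.} Suppose $\omega_\Phi=0$. By Lemma \ref{symslice}, $\omega_{\Phi^\xi}=0$ for every $\xi$. So $\Phi^\xi$ is negligible, and (\ref{singular}) shows that all $D_z(\Phi)$ vanish. As in Step 3, $\Phi$ differs by a negligible function from a sum of functions as in Step 1. Each of these has vanishing Kloosterman integrals, since the partition of unity is $N$-invariant. So each of them is negligible.
\end{proof}

\section{Spherical test functions}\label{sec:spherical}

In this section the residue characteristic is odd and $\psi$ has conductor $\gO$.

\subsection{An uncertainty principle}

Let $\cE_m$ be the space of $\omega\in\cK_n$ such that $\omega$ is supported where $v(\det a)\ge m$ and $\check\omega$ is supported where $v(\det a)\le m$.

\begin{lemma}\label{uncertainty}
Let $\omega\in\cK_n$ be nonzero and supported where $v(\det a)\ge m$, and suppose $\check\omega$ is supported where $v(\det a)\le\tilde m$. Then $m\le\tilde m$.

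Suppose $m=\tilde m$. Let $m'$ be the minimum of $v(\det a')$ on the support of $\omega$, with $m'=0$ if $n=1$, and put $e=m-m'$. Then:
\begin{enumerate}
\item If $v(\det a')=m'$ then $\omega(a',s)=\omega(a',0)\,1_{\gP^e}(s)$.
\item The support of $\omega$ contains a point with $v(\det a')=m'$ and $v(a_1)\le\cdots\le v(a_n)=e$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $n=1$, the hypothesis says that $\omega$ is supported in $\gP^m$ and invariant under $\gP^{\tilde m}$, and everything is clear.

Let $n\ge2$. A slice $\omega[b]$ is supported where $v(\det a')\ge m'$, and its transform is supported where $v(\det a')\le\tilde m-v(b)$. By induction, $\omega[b]=0$ unless $v(b)\le\tilde m-m'$. So each $\omega(a',\cdot)$ is invariant under $\gP^{\tilde m-m'}$. If $v(\det a')=m'$, this function is also supported in $\gP^{m-m'}$. This gives $m\le\tilde m$ and (1).

Now let $m=\tilde m$ and $v(b)=e$. By (1),
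\begin{equation}\label{bottomslice}
\omega[b](a')=q^{-e}\,\gamma(ba')^{-1}\,\psi(b/a_{n-1})\,\omega(a',0)\qquad\text{if }v(\det a')=m'.
\end{equation}
Thus $\omega[b]$ is a nonzero element of $\cE_{m'}$ in rank $n-1$. Choose one such $b$ and a point $a'$ as in (2) for $\omega[b]$.

For every $b$ of valuation $e$, statement (2) shows that the minimum of $v(a_1\cdots a_{n-2})$ on the support of $\omega[b]$ is attained where $v(\det a')=m'$. By (\ref{bottomslice}), that part of the support does not depend on $b$. So (1) applies at $a'$ to all these slices, and $\omega[b](a')$ is unchanged when $a_{n-1}$ is replaced by $-a_{n-1}$.

This replacement multiplies the Weil index in (\ref{bottomslice}) by $(-1,ba_{n-1})$, which depends only on valuations. Hence $\psi(2b/a_{n-1})$ takes the same value at all $b$ of valuation $e$. Differences of such elements generate $\gP^e$, so $v(a_{n-1})\le e$. The point $(a',\varpi^e)$ satisfies (2).
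\end{proof}

Let $f\in C_c^\infty(\tG)$ be right $K$-invariant and of {\it degree} $m$, that is, supported where $v(\det g)=m$. Put
$$\phi_f(g)=q^{-3m(n-1)/4}f(g\,\bt_n(\varpi^m)),\qquad g\in H,$$
and let $\overline\omega_f$ be the function $\omega_\phi$ attached to $\phi=\phi_f\otimes1_{\gP^m}$. By (\ref{fphi}), $\overline\omega_f$ agrees with $\omega_f$ where $v(\det a)=m$.

\begin{lemma}\label{extension}
The function $\overline\omega_f$ lies in $\cE_m$.
\end{lemma}

\begin{proof}
We may assume $n\ge2$. The function $\phi_f$ is right invariant under the groups $\bx_{in}(\gP^{-m})$ and $\bx_{nj}(\gP^m)$. In particular $\overline\omega_f=\omega_{\phi_f}$.

We claim that each $W_k$ is a constant multiple of $\int_{U_k}\phi_f(gu)\theta_0(u)\,du$. Assume this for $k+1$, and put
$$\beta(x,y)=\int_{U_k\cap U_{k+1}}\phi_f(g\,\bx_{n,k+1}(y)\,\bx_{kn}(x)\,u)\,\theta_0(u)\,du.$$
Then $W_k(g)$ is a constant times $\iint\beta$. Translating $y$ by $y'\in\gP^m$ multiplies $\beta$ by $\psi(\pm xy')$. So $\int\beta(x,y)\,dy=0$ unless $x\in\gP^{-m}$, and in that case $\beta(x,y)=\beta(0,y)$. The claim follows.

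The group $\bx_{n1}(F)$ normalizes $U_1$ and fixes $\theta_0$. So $W_1$ is right invariant under $\bx_{n1}(\gP^m)$. By Lemma \ref{metaslice}, $\overline\omega_f^{(1)}(a)$ is invariant under translation of $a_1$ by $(a_2\cdots a_n)^{-1}\gP^m$. This is the required condition on the transform.
\end{proof}

\subsection{Integral forms of a given determinant}

\begin{proposition}\label{explicit}
For $m\ge0$, let $\Phi_m$ be the characteristic function of the set of symmetric matrices over $\gO$ with $v(\det x)=m$. Then
\begin{align*}
\Phi_m\quad&\text{matches}\quad q^{3m(n-1)/4}\,1_{K\bt_n(\varpi^m)},\\
\Hasse\cdot\,\Phi_m\quad&\text{matches}\quad q^{3m(n-1)/4}\,1_{\bt_n(\varpi^m)K}.
\end{align*}
\end{proposition}

\begin{proof}
Let $\Phi$ be the characteristic function of the lattice of integral symmetric matrices. It is its own Fourier transform. By Lemmas \ref{symslice} and \ref{extension}, the difference $\omega=\omega_\Phi-\overline\omega_{1_K}$ lies in $\cE_0$. Both terms vanish unless $a_1\in\gO$.

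If $\omega\ne0$, Lemma \ref{uncertainty}(2) gives a point of its support with $0\le v(a_1)\le\cdots\le v(a_n)$ and $\sum v(a_i)=0$. All the $a_i$ are then units. At such a point both integrands are supported on integral unipotent matrices, and both terms equal $1$. So $\omega=0$.

Restricting to $v(\det a)=m$ and using (\ref{fphi}) gives the first assertion. By (\ref{iotahasse}) we have $\omega_{f\circ\iota}=\Hasse\cdot\,\omega_f$, which gives the second.
\end{proof}

\subsection{Hecke operators}

For $h\in\cR_n$, let $z_h$ be the element of the Bernstein center \cite{Be} of $G$ that is given by $h$ on the unramified block and by zero on the other blocks. On $K$-fixed vectors it acts as $h$. It commutes with $N$, so by Proposition \ref{transfer} the rule $z_h\omega_\Phi=\omega_{z_h\Phi}$ defines an operator on $\bX_n=\bY_n$.

\begin{proposition}\label{hecke}
If $f\in C_c^\infty(\tG)$ is right $K$-invariant then $z_h\,\omega_f=\omega_{\rho(\tilde h)f}$. In particular, $h\Phi_0$ matches $\rho(\tilde h)1_K$.
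\end{proposition}

\begin{proof}
The case $n=1$ is immediate, and we argue by induction. We may assume that $f$ has degree $m$ and $h$ is homogeneous of degree $e$. Then $\rho(\tilde h)f$ has degree $m-2e$.

On the vectors of a given level, $z_h$ acts through a function supported where $v(\det g)=e$. Suppose $\omega_\Phi\in\cE_m$. Then $\omega_\Phi$ is unchanged if we cut $\Phi$ down to the set $v(\det x)\ge m$. It is also unchanged if we cut $\widehat\Phi$ down to the set $v(\det y)\ge-m$. Using these two representatives, we see that $z_h\omega_\Phi\in\cE_{m-2e}$. Hence
$$z_h\,\overline\omega_f-\overline\omega_{\rho(\tilde h)f}\in\cE_{m-2e}.$$
It suffices to show that this difference vanishes. Put $\partial\omega(a')=\omega(a',0)$. By Lemma \ref{uncertainty}(1), it is enough to show that $\partial$ kills it.

Define $h'\in\cR_{n-1}$ by
$$h'(X_1,\dots,X_{n-1})=h(q^{1/2}X_1,\dots,q^{1/2}X_{n-1},\,q^{(n-1)/2}).$$
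The functions $\Phi'$ and $f'$ below have compact support in each degree, and we apply Hecke operators to them degree by degree.

We have $\partial\omega_\Phi=\omega_{\Phi'}$, where
$$\Phi'(x')=|\det x'|^{1/2}\int(u(z)\Phi)(\diag(x',0))\,\psi(2z_{n-1})\,dz.$$
In each degree this integral is a finite sum. Consider the map that sends $\Phi$ to
$$g\mapsto\bigl(x'\mapsto|\det x'|^{1/2}(g\Phi)(\diag(x',0))\bigr).$$
It is a $G$-map to the normalized induction of $C^\infty(\cS_{n-1})|\det|^{-1/2}\otimes|\cdot|^{-(n-1)/2}$ from the lower triangular parabolic subgroup of type $(n-1,1)$. Since the Bernstein center is compatible with parabolic induction,
\begin{equation}\label{bdrysym}
\partial\,z_h=z_{h'}\,\partial .
\end{equation}

Let $P$ be the standard parabolic subgroup of type $(n-1,1)$. For $l$ in the inverse image of its Levi factor, put $f_P(y;l)=\delta_P(l)^{1/2}\int f(y\,l\,u(z))\,dz$. For $g\in\tG_{n-1}$, define
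$$f'(g)=|\det g|^{1/4}\sum_{j\in\Z}q^{-j(n-1)/4}\int f_P\bigl(\tp u(z);\ \bt_n(\varpi^j)\,g\bigr)\,\psi(z_{n-1})\,dz.$$
This function is right invariant under $\GL_{n-1}(\gO)$, and only $j=m-v(\det g)$ contributes to it.

By definition, $\partial\overline\omega_f(a')$ is $\gamma(a')\,\omega_{f_1}(a')$, where
$$f_1(g)=|\det g|^{(n+2)/4}\iint\phi_f\bigl(\tp u(z)\,g\,\bt_n(\det g)^{-1}u(z')\bigr)\,\psi(z_{n-1})\,dz\,dz'.$$
Insert the definition of $\phi_f$. Moving $\bt_n(\varpi^m)$ past $u(z')$ contributes $q^{m(n-1)}$, and moving $\bt_n(\varpi^j)$ past $g$ contributes $(\det g,\varpi)^j$. Since $\delta_P(\bt_n(\varpi^j)g)=|\det g|\,q^{j(n-1)}$, we find that $f_1(g)=(\det g,\varpi)^jf'(g)$. Thus
\begin{equation}\label{bdrymeta}
\partial\overline\omega_f=\kappa\cdot\omega_{f'},\qquad\kappa(a')=\gamma(a')\,(\det a',\varpi)^{m-v(\det a')}.
\end{equation}
The function $\kappa$ depends on $m$ only through its parity. It extends to a $G_{n-1}$-invariant function on $\cS_{n-1}$, so multiplication by $\kappa$ commutes with $z_{h'}$.

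By the Iwasawa decomposition, $\rho(\tilde h)$ acts on $f_P(y;\cdot)$ through the element of the Hecke algebra of the Levi factor whose Satake transform is $h$. In the formula for $f'$, the sum over $j$ makes the central element $\bt_n(\varpi^2)$ act by $q^{(n-1)/2}$. The factor $|\det g|^{1/4}$ replaces $X_i$ by $q^{1/2}X_i$. So $(\rho(\tilde h)f)'=\rho(\widetilde{h'})f'$. By (\ref{bdrysym}), (\ref{bdrymeta}) and induction,
$$\partial z_h\overline\omega_f=\kappa\cdot z_{h'}\omega_{f'}=\kappa\cdot\omega_{(\rho(\tilde h)f)'}=\partial\overline\omega_{\rho(\tilde h)f}.$$
This completes the proof.
\end{proof}

\section{Lemmas at the real place}\label{sec:real}

In this section $F=\R$. Representations are taken in their smooth globalizations, and linear forms are continuous.

\subsection{Eigendistributions}

The next lemma allows us to avoid matching general test functions at infinity. The argument is Shalika's \cite{Sha}.

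\begin{lemma}\label{bigcell}
Let $T$ be a distribution on $\cS$ that is equivariant under a nondegenerate character of $N$, or a distribution on $\tG$ that is right equivariant under such a character. Suppose $T$ is an eigenvector of the Casimir operator. If $T$ vanishes on the big cell then $T=0$.
\end{lemma}

\begin{proof}
After a translation by the diagonal torus, we may assume that all the $E_{i,i+1}$ act on $T$ by the same nonzero scalar. The Casimir operator is $2\sum_{i<j}E_{ji}E_{ij}$ plus a polynomial in the $E_{ii}$. So $YT=DT$, where $Y=\sum E_{i+1,i}$ and $D$ is a polynomial in the $E_{ii}$.

Let $B$ be the upper triangular Borel subgroup. Stratify $\cS$ by the orbits of $B$, and $\tG$ by the inverse images of the orbits of $\tp B\times B$. Suppose $T\ne0$. Choose a stratum $O$ of largest dimension that meets the support, and a point $x$ in the intersection. Near $x$, the distribution $T$ is supported on $O$. It has some transversal order $k$ there and a nonzero transversal symbol. The stratum $O$ is attached to a permutation $w\ne1$, where $w(i)$ is the row of the nonzero entry in column $i$ of a monomial representative. Choose $i$ with $w(i+1)<w(i)$.

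In the case of $\cS$, the point $x$ is relevant. Otherwise, near $x$ we can find a combination of the vector fields of ${\rm Lie}(N)$, with smooth coefficients, that vanishes along $O$ and multiplies $T$ by a nowhere zero function. It acts nilpotently on the normal bundle, hence on the transversal symbol. This is a contradiction.

We claim that $Y$ is not tangent to $O$ at $x$. Since ${\rm Ad}(N)Y\subset Y+{\rm Lie}(B)$, we may assume $x$ is monomial. The matrix entry in position $(w(i+1),i)$ vanishes on the tangent space of $O$ at $x$. On $\tG$, that entry of $xY$ is nonzero. On $\cS$, that entry of $xY+\tp(xY)$ is $\xi_i+\xi_{i+1}=2\xi_i$, by (\ref{relevant}). This proves the claim.

So, on a small neighborhood of $x$, the distribution $YT$ has transversal order $k+1$. But $DT$ has transversal order at most $k$. This contradiction proves the lemma.
\end{proof}

\subsection{Invariant linear forms}

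For the rest of this section, $n=2r$ and $\pi_\infty$ is induced from $\cD=\cD_{k_1}\otimes\cdots\otimes\cD_{k_r}$, with weights as in \S\ref{sec:overview}. It is self-dual. Its restriction to $\SL_n(\R)$ is a sum $\pi^+\oplus\pi^-$ of two irreducible representations, which are exchanged by the elements of negative determinant.

\begin{lemma}\label{multone}
Let $\nu\in\cS$, and let $G_\nu^\circ$ be the identity component of its orthogonal group. Then $\Hom_{G_\nu^\circ}(\pi_\infty,\C)=0$ unless $\nu$ has signature $(r,r)$. For that signature, $\Hom_{G^\circ_\nu}(\pi^+,\C)$ and $\Hom_{G_\nu}(\pi_\infty,\C)$ have dimension at most one.
\end{lemma}

\begin{proof}
Let $P=MU$ be the standard parabolic subgroup of type $(2,\dots,2)$. Filter $\pi_\infty$ by the orbits of $G_\nu^\circ$ on $P\backslash G$ and by transversal order. (See \cite{CS} for this form of Bruhat's theory.) Each orbit corresponds to a monomial matrix $x\in\cS$ equivalent to $\nu$. Let $w$ be its permutation, let $\sigma(Z)=-x^{-1}\,\tp Z\,x$, and let $P_x=P\cap G^\circ_x$. The orbit contributes at most
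\begin{equation}\label{bruhat}
\sum_{m\ge0}\dim\Hom_{P_x}\bigl(\cD\otimes\delta_P^{1/2}\otimes{\rm Sym}^m\mathcal N,\ \delta_{P_x}\bigr),
\end{equation}
where the conormal space $\mathcal N$ is a subspace of $\mathfrak u\cap\sigma\mathfrak u$.

Suppose $w$ does not preserve every block. Choose a real diagonal matrix $c$ that is constant on the blocks and strictly decreasing from block to block. Then $\lambda=c+\sigma c$ lies in $\mathfrak p_x$, and it has positive weights on $\mathcal N$. Let $\mathfrak v$ be the sum of its positive weight spaces in $\mathfrak m$.

The roots with $\alpha(c)>0>\alpha(\sigma c)$ are permuted by $-\sigma$, so their sum vanishes on $\lambda$. Therefore
$$\tr(\lambda\,|\,\mathfrak p\cap\sigma\mathfrak p)=\tr(\lambda\,|\,\mathfrak u)+\tr(\lambda\,|\,\mathfrak v).$$
The involution $\sigma$ permutes the root spaces of $\mathfrak p\cap\sigma\mathfrak p$. It acts by $-1$ on those it preserves, which are spanned by matrices $E_{i,w(i)}$. At least one of these lies in $\mathfrak u$. Hence
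\begin{equation}\label{modulus}
\tr(\lambda\,|\,\mathfrak p_x)<\tfrac12\tr(\lambda\,|\,\mathfrak u)+\tfrac12\tr(\lambda\,|\,\mathfrak v).
\end{equation}

If $Z\in\mathfrak v$ then $\sigma Z\in\mathfrak u$ and $Z+\sigma Z\in\mathfrak p_x$. Filter ${\rm Sym}^m\mathcal N$ by the weights of $\lambda$. A nonzero term in (\ref{bruhat}) then gives a $\mathfrak v$-invariant linear form on $\cD$, such that $\lambda$ acts on the resulting quotient by a real number at most $\tr(\lambda\,|\,\mathfrak p_x)-\frac12\tr(\lambda\,|\,\mathfrak u)$. But the only normalized exponent of $\cD_k$ is $|t_1/t_2|^{(k-1)/2}$, so this number is at least $\frac12\tr(\lambda\,|\,\mathfrak v)$. This contradicts (\ref{modulus}).

There remain the open orbits, for which $x$ is block diagonal. Since $\cD_k$ has no $\SO(2)$-fixed vector, every block must have signature $(1,1)$. So $\nu$ has signature $(r,r)$. There is just one such orbit, because ${\rm O}(1,1)^r$ meets every component of ${\rm O}(r,r)$.

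Write $\cD_k=\cD_k^+\oplus\cD_k^-$. The Harish-Chandra module of each summand is generated by its extreme weight vector under the Lie algebra of $\SO(1,1)$. So each of the $2^r$ summands of $\cD$ has at most a one-dimensional space of linear forms invariant under $(\SO(1,1)^\circ)^r$. The group $P_x$ contains products of reflections in any two blocks, and these permute the summands with two orbits. Hence $\dim\Hom_{G_\nu^\circ}(\pi_\infty,\C)\le2$. The remaining assertions follow, since $G_\nu$ contains elements that exchange $\pi^+$ and $\pi^-$.
\end{proof}

\subsection{A cohomological test vector}\label{sec:testvector}

Let $\nu=\diag(1,-1,\dots,1,-1)$. Let $\mathfrak g=\mathfrak k\oplus\mathfrak s$ be the complexified Cartan decomposition of $\mathfrak{sl}_n$, and let $\mathfrak h$ be the complexified Lie algebra of $G_\nu$. Then $\dim(\mathfrak h\cap\mathfrak s)=r^2$. Fix a real generator $y$ of $\bigwedge^{r^2}(\mathfrak h\cap\mathfrak s)$.

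Put $\mu_i=k_i/2-(r+1-i)$. Let $V$ be the algebraic representation of $G$ with highest weight $\mu=(\mu_1,\dots,\mu_r,-\mu_r,\dots,-\mu_1)$. It is self-dual and defined over $\Q$. Our assumption on the weights says that the $\mu_i$ all have the same parity. So $V\otimes\det^{\mu_1}$ is a polynomial representation with even highest weight. It therefore has a nonzero $G_\nu$-invariant linear form $\ell_V$, defined over $\Q$.

The relative Lie algebra cohomology of $\pi_\infty\otimes V$ in degree $r^2$ is
$$\Hom_{\SO(n)}\bigl(\textstyle\bigwedge^{r^2}\mathfrak s,\ \pi_\infty\otimes V\bigr).$$
It has a basis $\eta^+,\eta^-$ coming from $\pi^+$ and $\pi^-$, and ${\rm O}(n)/\SO(n)$ exchanges these two vectors \cite{Cl,VZ}. For $\eta$ in this space, put $v_\eta=(1\otimes\ell_V)\eta(y)\in\pi_\infty$.

\begin{lemma}\label{testvector}
If $\ell\in\Hom_{G_\nu}(\pi_\infty,\C)$ is nonzero, then $\ell(v_\eta)\ne0$ for at least one of the two classes $\eta=\eta^+\pm\eta^-$.
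\end{lemma}

\begin{proof}
It suffices to show that $\ell(v_{\eta^+})\ne0$. The module $\pi^+$ is $A_{\mathfrak b}(\mu)$, where $\mathfrak b$ is a Borel subalgebra that is stable under the Cartan involution and contains the centralizer of the block diagonal subgroup $\SO(2)^r$. The involution defining $\mathfrak h$ acts by $-1$ on this Cartan subalgebra. So $\mathfrak g=\mathfrak b\oplus\mathfrak h$, and the same holds for the opposite Borel subalgebra. Let $\mathfrak u$ be the nilradical of $\mathfrak b$, and let $\tau$ be the lowest $\SO(n)$-type of $\pi^+$.

View $\eta^+$ as a map $\bigwedge^{r^2}\mathfrak s\otimes V^\vee\to\pi^+$. By \cite{VZ}, it is the orthogonal projection onto the copy of $\tau$ generated by $\bigwedge^{r^2}(\mathfrak u\cap\mathfrak s)\otimes v_0$, where $v_0\in V^\vee$ is a highest weight vector. The decomposition $\mathfrak s=(\mathfrak b\cap\mathfrak s)\oplus(\mathfrak h\cap\mathfrak s)$ shows that $y$ is not orthogonal to $\bigwedge^{r^2}(\mathfrak u\cap\mathfrak s)$. The vector $\ell_V$ generates $V^\vee$ under the opposite Borel subalgebra, so it is not orthogonal to $v_0$. Thus $v_{\eta^+}$ is a nonzero vector of $\tau$ fixed by $\SO(n)\cap G_\nu^\circ$. This is a symmetric subgroup of $\SO(n)$, so $v_{\eta^+}$ spans its fixed vectors in $\tau$.

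We now use the following case of the results of Sun \cite[\S\S1.1--1.3]{Su}.
\begin{quote}
Consider a connected reductive group, the identity component $L$ of a symmetric subgroup, and a Borel subalgebra complementary to the complexified Lie algebra of $L$. Assume that $L$ and the Borel subalgebra are stable under a Cartan involution. Suppose the bottom layer of a module cohomologically induced from a character has a nonzero vector fixed by the maximal compact subgroup of $L$. Then the module has a continuous $L$-invariant linear form that is nonzero on the bottom layer.
\end{quote}
(His surjectivity theorem for compact groups supplies the hypothesis of his test vector theorem, and continuity is automatic for symmetric subgroups.) By Lemma \ref{multone}, the restriction of $\ell$ to $\pi^+$ is a nonzero multiple of this linear form. So $\ell(v_{\eta^+})\ne0$.
\end{proof}

\section{The global comparison}\label{sec:global}

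We return to the notation of the introduction. Let $c=(c_p)$ be a family of Satake parameters, given for almost all $p$. Let $L(c)\subset L^2(AG(\Q)\backslash G(\A))$ be the closed span of the irreducible subrepresentations with parameter $c_p$ at almost all $p$. Define $\widetilde L(c)$ in the same way for $\tG$. We write $\pr_c$ for both orthogonal projections, and we put
$$J_c(f)=W_{\pr_c\Pi_f}(1).$$
Note that $\Pi_f$ has compact support modulo $AG(\Q)$. The maps $\Phi\mapsto\Theta_\Phi$ and $f\mapsto\Pi_f$ are equivariant for right translation.

\subsection{Finiteness}

\begin{lemma}\label{finiteness}
All irreducible summands of $\widetilde L(c)$ have the same infinitesimal character. The vectors of $\widetilde L(c)$ of a given level form a representation of $\tG(\R)$ of finite length. The Whittaker functions of the smooth ones, restricted to $\tG(\A_\fin)$, form a finite-dimensional space.
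\end{lemma}

\begin{proof}
The second assertion follows from the first by Harish-Chandra's finiteness theorems. The third then follows because a Harish-Chandra module of finite length is finitely generated over the enveloping algebra of ${\rm Lie}(N)$.

Let $\sigma$ be a summand, with infinitesimal character $(\lambda_1,\dots,\lambda_n)$. The map $g\mapsto g\,\bt_{n+1}(\det g)^{-1}$ is a bijection from $\tG$ to a Levi subgroup of $\widetilde\SL_{n+1}$. It respects multiplication up to $(\det g,\det g')$. So multiplication by $\prod_v\gamma_v(\det g)\gamma_v(1)^{-1}$ turns $\sigma$ into a discrete automorphic representation of that Levi subgroup.

Twist it by $|\det|^s$ and induce to $\widetilde\SL_{n+1}$. Compose the standard intertwining operator to the opposite parabolic subgroup with the one going back. Globally, the composite is the identity \cite{MW}. Locally, it is a nonzero scalar $j_v(s)$, and $j_p(s)$ is a rational function of $p^{-s}$ \cite{Li}. At almost all $p$, the action of the two operators on spherical vectors depends only on $c_p$, by the Gindikin--Karpelevich formula \cite{KP,Ga}. So, for large $S$, the product $\prod_{v\in S}j_v(s)$ is the same for any two given summands $\sigma$ and $\sigma'$.

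Embed $\sigma_\infty$ in a principal series. Then $j_\infty(s)$ is a product of $n$ scalars for $\widetilde\SL_2(\R)$, taken at $z=s+\lambda_i$. On a vector of weight $k$, the rank one operator is a constant times
$$\frac{2^{-z}\,\Gamma(z)}{\Gamma(\frac{z+1+k}2)\,\Gamma(\frac{z+1-k}2)}.$$
By the reflection formula, $j_\infty(s)\prod_i(s+\lambda_i)$ has period $2$.

It follows that $\prod_i(s+\lambda_i)/(s+\lambda'_i)$ is the product of a function of period $2$ and finitely many rational functions of the various $p^{-s}$. At $s=s_0+2m$, with $s_0$ generic and $m\to\infty$, it therefore has the form $CB^m(1+O(4^{-m}))$. It tends to $1$, so $B=C=1$. A rational function of $m$ that tends to $1$ exponentially fast is constant. Hence $\lambda$ and $\lambda'$ agree up to order.
\end{proof}

In particular, Lemma \ref{bigcell} applies to the distribution $f_\infty\mapsto J_c(f_\infty\otimes f_\fin)$.

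For a smooth $\Psi\in\widetilde L(c)$, put $\Psi^*(g)=\overline{\Psi(g^*)}$. The automorphism $g\mapsto g^*$ preserves $K^S$ and inverts the elements $\bt_i(p^2)$. Combined with complex conjugation, it therefore takes each Hecke operator to its adjoint. So $\Psi^*\in\widetilde L(c)$. With a suitable Haar measure, unfolding gives
\begin{equation}\label{poincare}
\langle\Pi_f,\Psi\rangle=\int f(g)\,W_{\Psi^*}(g^*)\,dg=\int f(g)\,\overline{W_\Psi(Jg)}\,dg,
\end{equation}
where $J\in G(\Q)$ is the antidiagonal permutation matrix.

Thus the closed span of the vectors $\pr_c\Pi_f$ is the orthogonal complement of the forms with $W_\Psi=0$. A nonzero cusp form has $W_\Psi\ne0$, by its Fourier expansion along the mirabolic subgroup \cite{Sha,KP}. Since $W_{\pr_c\Pi_f}(g)=J_c(\rho(g)f)$, we conclude:
\begin{equation}\label{nonzero}
\text{if $\widetilde L(c)$ contains a nonzero cusp form, then $J_c\ne0$.}
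\end{equation}

\subsection{Rapid decay}

The function $\Theta_\Phi$ need not be square integrable. We correct this with one Hecke operator, following an idea of Lindenstrauss and Venkatesh \cite{LV}. Put
$$\gd_p=\prod_{i\ne j}(1-pX_i/X_j)\in\cR_n.$$

\begin{lemma}\label{decay}
If $\Phi=\otimes\Phi_v$ and $\Phi_p$ is $G(\Z_p)$-invariant, then $\Theta_{\gd_p\Phi}$ and all its derivatives are rapidly decreasing.
\end{lemma}

\begin{proof}
Let $P=MU$ be the stabilizer of $V_k=\langle e_1,\dots,e_k\rangle$, where $0<k<n$. Let $x\in\cS(\Q_p)$ satisfy $\Delta_k(x)=0$, and put
$$\lambda(g)=\int_{U_x\backslash U}(ug\,\Phi_p)(x)\,du,\qquad g\in G(\Q_p).$$
We first show that $\gd_p$ kills $\lambda$.

Let $R$ be the radical of $x$ on $V_k$, and let $j>0$ be its dimension. After moving $x$ by $P$, the coordinate space is a sum $R\oplus V'\oplus V''\oplus R'$ of consecutive blocks. Here $V_k=R\oplus V'$, and the blocks $V'$ and $V''$ are nondegenerate and orthogonal to all the others. The blocks $R$ and $R'$ are isotropic and paired by the identity matrix. Let $Q$ be the corresponding standard parabolic subgroup.

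The unipotent radical of $Q$ is generated by $U$ and its intersection with the orthogonal group of $x$. So $\lambda$ is left invariant under it. The element $m(a)=\diag(a,1,1,\tp a^{-1})$ fixes $x$. It has determinant $(\det a)^n$ on $\mathfrak u$ and $(\det a)^{j-1}$ on $\mathfrak u_x=\bigwedge^2R$, while $\delta_Q(m(a))^{1/2}=|\det a|^{n-j}$. So the restriction $\lambda_0$ of $\delta_Q^{-1/2}\lambda$ to the Levi factor of $Q$ satisfies
$$\lambda_0(m(a)\,l)=|\det a|\,\lambda_0(l).$$

As a function of the first and last blocks $a$ and $b$, it follows that $\lambda_0$ is $|\det a|$ times a bi-$\GL_j(\Z_p)$-invariant function of $\tp a\,b$. So a Hecke operator $h$ of the first block acts on it in the same way as $|\det|\,h$ in the last block. Consequently $\cR_n$ acts through restriction to the locus where $X_{n-j+i}=pX_i$ for $1\le i\le j$. The polynomial $\gd_p$ vanishes on this locus, which proves our first assertion.

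Now let $\Theta=\Theta_{\gd_p\Phi}$. It has uniform moderate growth. Let $g$ lie in a Siegel set, with torus component $t$ of determinant $1$. If $x\in\cS(\Q)$ contributes to $\Theta(ug)$ for some $u\in U(\A)$, then the scalar $z$ lies in a fixed compact set. If moreover $\Delta_k(x)\ne0$, the product formula bounds $t_1\cdots t_k$.

So when $t_k/t_{k+1}$ is large, only matrices with $\Delta_k(x)=0$ contribute. The constant term of $\Theta$ along $P$ then unfolds to a sum of integrals over $U_x(\A)\backslash U(\A)$, and their factors at $p$ vanish. But $\Theta$ minus this constant term decreases rapidly in $t_k/t_{k+1}$, by \cite[I.2.10]{MW}. Choosing $k$ to maximize this ratio proves that $\Theta$ decreases rapidly. Its derivatives are functions of the same form.
\end{proof}

\subsection{Proof of Theorem \ref{spectralthm}}

\begin{proposition}\label{identity}
Let $\Phi$ and $f$ be as in Theorem \ref{spectralthm}, and let $c$ be any family. For all large $p$, the Whittaker function of $\pr_c\Theta_{\gd_p\Phi}$ takes the value $\gd_p(c_p)\,J_c(f)$ at $1$.
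\end{proposition}

\begin{proof}
Fix a level at which $\Phi$ and $f$ are invariant. At this level, $L(c)$ and $\widetilde L(c)$ have finitely many irreducible summands. This follows from strong multiplicity one and from Lemma \ref{finiteness}. Choose $S$ so large that, for $p\notin S$, these summands have parameter $c_p$, and $\Phi_p$ and $f_p$ are the functions $\Phi_0$ and $1_K$. Let $\cR^S$ be the restricted tensor product of copies of $\cR_n$ indexed by the primes outside $S$.

For $h\in\cR^S$, the functions $h\Phi$ and $\rho(\tilde h)f$ are sums of matching pure tensors, by Proposition \ref{hecke}. Only rational points of the big cell contribute to the Whittaker coefficients of $\Theta_{h\Phi}$ and $\Pi_{\rho(\tilde h)f}$ at $1$. So each coefficient is the integral over $A$ of a sum of products of local Kloosterman integrals, indexed by the rational diagonal matrices. The normalizing factors satisfy the product formula. Hence
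\begin{equation}\label{geometric}
W_{h\Theta_\Phi}(1)=W_{\tilde h\Pi_f}(1).
\end{equation}

Fix $p\notin S$ and replace $h$ by $h\gd_p$. By Lemma \ref{decay}, both $\gd_p\Theta_\Phi$ and $\tilde\gd_p\Pi_f$ are smooth square-integrable vectors. By the Dixmier--Malliavin theorem, each is a finite sum of square-integrable vectors smoothed by test functions at infinity. So each side of (\ref{geometric}) is a finite sum of matrix coefficients of $h$ on the corresponding $L^2$ space of our level.

The algebra $\cR^S$ acts on the direct sum of these two spaces as a commutative $*$-algebra of bounded operators. The projection onto its eigenspace for $c$ lies in its bicommutant, hence in its strong closure. So (\ref{geometric}) remains true when $h$ is replaced by this projection.

By the spectral decomposition \cite{MW}, the eigenspace lies in the discrete spectrum. Indeed, along each continuous family the Satake parameter takes a given value only on a null set. Thus the projection is $\pr_c$, and the proposition follows.
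\end{proof}

Now let $c$ be the family attached to a cuspidal representation $\pi$. Its entries satisfy $p^{-1/2}<|X_i|<p^{1/2}$ by \cite{JS}, so $\gd_p(c_p)\ne0$. Also $L(c)=\pi$. Proposition \ref{identity} therefore gives $I_\pi(\Phi)=J_c(f)$. It remains to show that $\widetilde L(c)$ is cuspidal, so that $J_c=J_\pi$.

Suppose it is not. Take an automorphic form in a noncuspidal summand, and a parabolic subgroup that is minimal among those along which it has a nonzero constant term. After a translation, the constant term restricts to a nonzero cuspidal automorphic form on the Levi subgroup. This form generates a finite-dimensional space under the unramified Hecke algebras and the positive scalars of the blocks. Choose a common eigenvector and restrict a translate of it to each block. We find that $c$ is the union of twists, by powers of $|\det|$, of families $c_i$ that belong to cusp forms on groups $\tG_{n_i}(\A)$ with $n_i<n$.

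Each $c_i$ satisfies $\gd_p(c_{i,p})\ne0$ for almost all $p$. By (\ref{nonzero}) and Lemma \ref{bigcell}, $J_{c_i}(f)\ne0$ for some pure tensor $f$ with $f_\infty$ supported in the big cell. By Proposition \ref{transfer}, $f$ has a matching partner. So $L(c_i)\ne0$, by Proposition \ref{identity} in rank $n_i$. (For $n_i=1$ this is obvious.) Then $\pi$ agrees almost everywhere with a representation induced from automorphic representations of a proper Levi subgroup. This contradicts \cite{JS} and completes the proof of Theorem \ref{spectralthm}.\hfill$\square$

\medskip
By (\ref{poincare}), the vectors $\pr_c\Pi_f$ now span a dense invariant subspace of $\cA(\pi)$. By Lemma \ref{finiteness}, it contains every vector that is finite under the maximal compact subgroup at infinity. Therefore
\begin{equation}\label{allcoefficients}
\{W_\Psi|_{\tG(\A_\fin)}:\Psi\in\cA(\pi)\}=\{g\mapsto J_\pi(\rho(g)f):f\in C_c^\infty(\tG(\A))\}.
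\end{equation}

\section{Evaluating the identity}\label{sec:eval}

For coprime $d,d'$ prime to $S$, let $\Phi^S_{d,d'}$ be the product over $p\notin S$ of the functions $\Phi_m$ of Proposition \ref{explicit}, with $m=v_p(dd')$, multiplied by $\prod_{p\mid d'}\Hasse_p$. By that proposition, it matches
$$f^S_{d,d'}=(dd')^{3(n-1)/4}\,\rho(t_d^{-1})\,1_{t_{d'}K^S}.$$

\subsection{Proof of Theorem \ref{periodthm}}

We may assume $\varphi\ne0$. Let $\pi_S$ be the representation of $G(\Q_S)$ on $\pi^{K^S}$, and let
$$\mathcal M=\bigoplus_{\nu'}\Hom_{G_{\nu'}}(\overline\pi_S,\C).$$
Here $\nu'$ runs over a set of representatives, containing $\nu$, for the orbits in $\cS(\Q_S)$. This space is finite-dimensional \cite{Ba,De}. For $\ell\in\mathcal M$ and $\Phi_S\in C_c^\infty(\cS(\Q_S))$, the linear form
$$\varphi'\mapsto\sum_{\nu'}\int_{G_{\nu'}\backslash G(\Q_S)}\Phi_S(\tp g\,\nu'g)\ \ell_{\nu'}(g\varphi')\,dg$$
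on $\overline\pi_S$ is represented by a smooth vector in $\pi_S$. Let $\beta(\Phi_S,\ell)$ be the value of its Whittaker function at $1$. Let $\ell^{d,d'}\in\mathcal M$ have components $\Tr_{\nu'}(\,\cdot\,;d,d')$. Unfolding $\Theta_\Phi$ gives
$$I_\pi(\Phi_S\otimes\Phi^S_{d,d'})=\beta(\Phi_S,\ell^{d,d'}).$$

Suppose $\beta(\Phi_S,\ell)=0$ whenever $\Phi_S$ is supported in the big cell at infinity. By Lemma \ref{bigcell}, it vanishes for all $\Phi_S$. The Whittaker functional is nonzero on the irreducible representation $\pi_S$, so $\ell=0$. Hence these linear forms $\beta(\Phi_S,\cdot)$ fill out the dual of $\mathcal M$. Choose one that equals $\ell\mapsto\ell_\nu(\varphi)$, and use Proposition \ref{transfer} to choose $f_S$ matching $\Phi_S$. Theorem \ref{spectralthm} gives
$$\Tr_\nu(\varphi;d,d')=J_\pi(f_S\otimes f^S_{d,d'})$$
for all $d$ and $d'$.

Choose a level, containing $K^S$, at which $f_S$ is right invariant. Let $\Psi$ run over an orthonormal basis of $\cA(\pi)$ at this level, adapted to the types of the maximal compact subgroup at infinity. Put
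$$\Psi'(y)=\int_{\tG(\Q_S)}f_S(g)\,\Psi^*(yg^*)\,dg.$$
These forms lie in $\cA(\pi)$, are fixed by $K^S$, and have a common level. Since $t_{d'}^*=t_{d'}^{-1}$, Equation \ref{poincare} yields
\begin{align*}
J_\pi(f_S\otimes f^S_{d,d'})&=(dd')^{3(n-1)/4}\sum_\Psi W_\Psi(t_d^{-1})\,W_{\Psi'}(t_{d'}^{-1})\\
&=(dd')^{(n-1)/4}\sum_\Psi c_\Psi(d)\,c_{\Psi'}(d').
\end{align*}
The sum converges because the expansion of a smooth vector by types converges in the smooth topology.

By Lemma \ref{finiteness}, the sequences $c_\Psi$ and $c_{\Psi'}$ span finite-dimensional spaces. So the products $c_\Psi(d)c_{\Psi'}(d')$ span a finite-dimensional space of functions of $(d,d')$. Such a space is closed under pointwise limits, so the sum is a finite linear combination of these products.\hfill$\square$

\subsection{Orthogonal periods as integrals over cycles}

Assume from now on that $\pi$ has orthogonal weight, and use the notation of \S\ref{sec:testvector}. By Lemma \ref{multone}, we may fix $\ell$ spanning $\Hom_{G_\nu}(\pi_\infty,\C)$. If $\ell=0$ then $I_\pi=0$. In that case Theorem \ref{spectralthm}, Lemma \ref{bigcell} and (\ref{allcoefficients}) show that $\cC(\pi)=0$. The same holds for every $\pi^\alpha$, and there is nothing to prove. So, by Lemma \ref{testvector}, we may fix $\eta=\eta^+\pm\eta^-$ and assume that $\ell(v_\eta)=1$.

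Let $\Phi_\fin$ and $\varphi\in\overline\pi$ be fixed by a neat compact open subgroup $K'$ of $G(\A_\fin)$. Write $G(\A_\fin)=\bigsqcup_jG(\Q)g_jK'$ and $\Gamma_j=G(\Q)\cap g_jK'g_j^{-1}$. Using a Haar measure for which $K'$ has rational volume, put
\begin{equation}\label{Lambda}
\Lambda(\Phi_\fin,\varphi)={\rm vol}(K')\sum_j\sum_x\Phi_\fin(\tp g_j\,x\,g_j)\int_{\Gamma_{j,x}\backslash g_xG_\nu}\varphi(g,g_j)\,dg.
\end{equation}
Here $x$ runs over the $\Gamma_j$-classes of rational matrices of signature $(r,r)$, and $\tp g_xxg_x=\nu$. The sum is finite and does not depend on $K'$.

This expression is $G_\nu$-invariant in $\varphi$. So, if we put $L_\pi(\Phi_\fin,\varphi_\fin)=\Lambda(\Phi_\fin,v_\eta\otimes\varphi_\fin)$, then
$$\Lambda(\Phi_\fin,\varphi_\infty\otimes\varphi_\fin)=\ell(\varphi_\infty)\,L_\pi(\Phi_\fin,\varphi_\fin).$$
The other signatures contribute nothing to the periods of $\varphi$, by Lemma \ref{multone}. Regard $L_\pi(\Phi_\fin,\cdot)$ as a vector of $\pi_\fin$. Let $I_{\pi,\fin}(\Phi_\fin)$ be the value at this vector of a fixed nonzero Whittaker functional. By unfolding and by the uniqueness of Whittaker models for $G$,
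\begin{equation}\label{factorI}
I_\pi(\Phi_\infty\otimes\Phi_\fin)=I_\infty(\Phi_\infty)\,I_{\pi,\fin}(\Phi_\fin).
\end{equation}
The distribution $I_\infty$ is nonzero because $\ell\ne0$. By Lemma \ref{bigcell}, it is nonzero on the big cell.

\begin{proposition}\label{rationalI}
\begin{enumerate}
\item If $\alpha\in\Aut(\C/\Q^{\rm ab})$ then, for a suitable choice of Whittaker functional on $\pi^\alpha_\fin$, we have
$$\alpha(I_{\pi,\fin}(\Phi_\fin))=I_{\pi^\alpha,\fin}(\alpha\circ\Phi_\fin).$$
\item Fix a test function $\Phi'_S$ at the finite places of $S$. Then the numbers $d^{\mu_1/2}I_{\pi,\fin}(\Phi'_S\otimes\Phi^S_{d,1})$ generate a finitely generated subgroup of $\C$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\mathsf H$ be the direct limit over $K'$ of the groups
$$H_c^{r^2}\bigl(G(\Q)\backslash G(\A)/A\,\SO(n)K',\ V\bigr).$$
The closed differential form $\eta\otimes\varphi_\fin$ decreases rapidly, so it defines a class in $\mathsf H$ \cite{Bo}. These classes form the $\overline\pi_\fin$-isotypic part of the eigenspace of ${\rm O}(n)/\SO(n)$ that has the same sign as $\eta$. This follows from \cite{Cl,Fr}, since by \cite{JS} the Hecke eigenvalues of $\overline\pi$ occur neither in the boundary cohomology nor in the Eisenstein cohomology.

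The group $\Aut(\C)$ acts on $\mathsf H$ through the coefficients, and it commutes with $G(\A_\fin)$ and ${\rm O}(n)/\SO(n)$. So $\alpha$ gives an $\alpha$-linear equivariant isomorphism $\varphi_\fin\mapsto\varphi_\fin^\alpha$ from the contragredient of $\pi_\fin$ to that of $\pi^\alpha_\fin$.

Each domain of integration in (\ref{Lambda}) has at most four components. They have the form $\Gamma'\backslash gG_\nu^\circ$, with $\tp gxg=\nu$. The quotient of such a component by $\SO(n)\cap G_\nu^\circ$ is a manifold of dimension $r^2$, oriented by $y$. It maps properly to the locally symmetric space. The linear form $\ell_V\circ g^{-1}$ is a flat section of the dual local system over it, and the two together make a locally finite cycle. Normalize the measure on $G_\nu$ so that $\SO(n)\cap G_\nu^\circ$ has volume $1$ and $y$ has volume $1$. Then, by the definition of $v_\eta$, the integral of $v_\eta\otimes\varphi_\fin$ over the component is the pairing of this cycle with the class of $\eta\otimes\varphi_\fin$.

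The expression $(\det g)^{-\mu_1}\,\ell_V\circ g^{-1}$ is a polynomial in $g^{-1}$ with rational coefficients. It is invariant under left multiplication of $g^{-1}$ by $G_\nu$. By the first fundamental theorem of invariant theory, it is a polynomial $P(x)$ in $x=\tp g^{-1}\nu g^{-1}$, with coefficients in $V^\vee(\Q)$. Thus
$$\ell_V\circ g^{-1}=\pm|\det x|^{-\mu_1/2}\,P(x).$$
So $L_\pi(\Phi_\fin,\varphi_\fin)$ is a finite sum of terms
\begin{equation}\label{terms}
\pm\,{\rm vol}(K')\ \Phi_\fin(\tp g_j\,x\,g_j)\ |\det x|^{-\mu_1/2}\ \langle\eta\otimes\varphi_\fin,\ C\rangle,
\end{equation}
where $C$ is a cycle with the rational coefficient $P(x)$. The cycles and signs do not depend on $\pi$.

Square roots of rational numbers lie in $\Q^{\rm ab}$. Therefore
$$\alpha(L_\pi(\Phi_\fin,\varphi_\fin))=L_{\pi^\alpha}(\alpha\circ\Phi_\fin,\varphi_\fin^\alpha).$$
Since $\alpha$ fixes the values of $\theta$ on $N(\A_\fin)$, it carries a Whittaker functional of $\pi_\fin$ to one of $\pi_\fin^\alpha$. This proves (1).

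In (2), one group $K'$ serves for all $d$. So $I_{\pi,\fin}$ is a fixed finite linear combination of values $L_\pi(\cdot,\varphi_\fin)$. The matrices $x$ that occur lie in a fixed lattice. The ratios $|\det x|/d$ and the values of the test functions lie in fixed finite sets. Hence the cycles $C$ in (\ref{terms}) have a common denominator, with respect to an integral structure on the local system. A fixed cohomology class takes values in a finitely generated group on integral cycles. This proves (2).
\end{proof}

\subsection{Proof of Theorem \ref{algthm}}

By Proposition \ref{transfer}, every $f_\fin$ matches some $\Phi_\fin$. Put $J_{\pi,\fin}(f_\fin)=I_{\pi,\fin}(\Phi_\fin)$. Theorem \ref{spectralthm} and (\ref{factorI}) show that this is well defined, and that
$$J_\pi(f_\infty\otimes f_\fin)=I_\infty(\Phi_\infty)\,J_{\pi,\fin}(f_\fin)$$
for matching $\Phi_\infty$ and $f_\infty$ supported in the big cell. If $J_{\pi,\fin}(f_\fin)=0$, Lemma \ref{bigcell} then shows that $J_\pi(f_\infty\otimes f_\fin)=0$ for all $f_\infty$. So $J_\pi(f_\infty\otimes\,\cdot\,)$ is always a multiple of $J_{\pi,\fin}$, and it is a nonzero multiple for some $f_\infty$.

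Put $\widehat J_\pi(f_\fin)=J_{\pi,\fin}(|\det|^{-1/4}f_\fin)$. By (\ref{allcoefficients}),
$$\cC(\pi)=\{g\mapsto\widehat J_\pi(\rho(g)f_\fin):f_\fin\in C_c^\infty(\tG(\A_\fin))\}.$$
At a prime $p$, the Kloosterman integrals of $\Phi_p$ and of $|\det|^{-1/4}f_p$ are finite linear combinations of values of $\Phi_p$ and $f_p$. Since $n$ is even, the coefficients are built from rational numbers, roots of unity and $\sqrt p$. So they lie in $\Q^{\rm ab}$. Hence, for $\alpha\in\Aut(\C/\Q^{\rm ab})$, if $\Phi_p$ matches $|\det|^{-1/4}f_p$ then $\alpha\circ\Phi_p$ matches $|\det|^{-1/4}(\alpha\circ f_p)$. Proposition \ref{rationalI}(1) now gives
$$\alpha\bigl(\widehat J_\pi(f_\fin)\bigr)=\widehat J_{\pi^\alpha}(\alpha\circ f_\fin).$$
This proves statement (2).

Let $E=\Q(\pi)\Q^{\rm ab}$. By Lemma \ref{finiteness}, the elements of $\cC(\pi)$ of a given level form a finite-dimensional space. By (2), this space is stable under $\Aut(\C/E)$. Choose points of $\tG(\A_\fin)$ whose evaluation maps form a basis of its dual. The dual basis is fixed by $\Aut(\C/E)$, so its elements take values in $E$. This proves statement (1).

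Finally, let $\Psi\in\cA(\pi)$. Choose $f_\fin$ such that $W_\Psi(g)=J_{\pi,\fin}(\rho(g)f_\fin)$ on $\tG(\A_\fin)$. For large $S$ we have $f_\fin=f'_S\otimes1_{K^S}$. Let $\Phi'_S$ match $f'_S$. Then
$$c_\Psi(d)=d^{-(n-1)/4}\,J_{\pi,\fin}(f'_S\otimes f^S_{d,1})=d^{-(n-1)/4}\,I_{\pi,\fin}(\Phi'_S\otimes\Phi^S_{d,1}).$$
Since $\mu_1/2=(k_1-n)/4$, statement (3) follows from Proposition \ref{rationalI}(2).\hfill$\square$

\end{document}
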